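\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\BCop}{\mathrm{BC}_{\mathrm{op}}}

\title[]{Linear pencils, finite wreath products and the extension problem for the Baum--Connes conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Baum--Connes conjecture with coefficients in operator algebras, not necessarily selfadjoint, is preserved by arbitrary extensions of countable groups. In particular, it passes to overgroups of finite index. The usual conjecture with coefficients is obtained for every extension whose kernel satisfies the operator algebra version and whose quotient satisfies the usual one. No exactness or approximation property is assumed.
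\end{abstract}

\tableofcontents

\section{Introduction}

Permanence properties are one of the main reasons for studying the Baum--Connes conjecture with coefficients. Although this conjecture fails for some groups (\cite{HLS}), it holds for groups with the Haagerup property (\cite{HK}) and for hyperbolic groups (\cite{Laf12}), and it passes to subgroups and to finite products. Whether it is preserved by group extensions has been open since these permanence results were obtained.

Oyono-Oyono in \cite{Oyono}, and Chabert and Echterhoff in \cite{CE}, showed that the conjecture holds for an extension if it holds for the quotient and for the preimages of all finite subgroups of the quotient. The difficulty is therefore the passage to an overgroup of finite index. Schick treated certain torsion-free finite extensions, including the braid groups, in \cite{Schick}. Nishikawa and Petrosyan introduced in \cite{NP} a version of the conjecture in which all finite wreath products are part of the statement, and verified it for hyperbolic groups by building on Lafforgue's proof. Meyer showed in \cite{Meyer25} that, for one fixed coefficient algebra, the conjecture does not pass to finite extensions. Most recently, Wang, Wang, Zhang and Zhou proved in \cite{WWZZ} that the conjecture localized at the identity element, with real coefficients, is preserved by extensions. That localization discards the contribution of the nontrivial elements of a finite quotient, which is where the difficulty lies.

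In this paper we solve the extension problem for the conjecture with coefficients in operator algebras (Theorem \ref{thm: extensions}). Its assembly map is the usual one: it is integral, it is not localized, and it uses reduced crossed products. The only change is that the coefficient algebras need not be selfadjoint. The theorem uses no information about why the kernel satisfies the conjecture. As a consequence, a group satisfies the usual conjecture with coefficients whenever it has a normal subgroup satisfying the operator algebra version and the quotient satisfies the usual one (Corollary \ref{cor: classical}).

We do not settle the extension problem for C*-coefficients alone. Our hypothesis on the kernel is formally stronger than the usual conjecture, and we do not claim that the two are equivalent. Remark \ref{rem: where} locates the one step that needs the stronger hypothesis.

The proof converts the vanishing of K-groups for all coefficients into a null-homotopy that is \emph{linear} in the coefficients. Linear operations in different variables commute, so they can be applied in all coordinates of a wreath product at once without breaking the symmetry. The obstacle is that one operation may destroy the norm estimates needed to apply the next. We show that the estimates are restored by a similarity, which the remaining operations do not see. Two ingredients are borrowed. One is Higman's linearization trick (\cite{Higman}). The other is a scaling lemma of a kind known in robust control theory (\cite{Shamma}, \cite{BFT}) and related to Paulsen's similarity theorem (\cite{Paulsen}). We give proofs of both. The filtration of tensor powers in Section 4 is a standard device; compare \cite{CEKN}.

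The contents are as follows. Section 2 fixes notation, formulates the conjecture and records its formal permanence properties. In Section 3, we study linear operations and prove a vanishing theorem for tensor powers, which is the main technical result.

In Section 4, we apply this theorem to wreath products, to overgroups of finite index and to general extensions. In Section 5, we deduce from Lafforgue's work that hyperbolic groups satisfy our hypothesis, so that it is not restricted to groups whose $\gamma$-element is trivial.

\section{Preliminary definitions and results}

Groups are countable and discrete. Coefficient algebras and Hilbert spaces are separable, although auxiliary ambient algebras need not be. The symbol $\otimes$ denotes the minimal tensor product, and $\odot$ the algebraic one. We write $\mathcal A^+$ for the unitization of a Banach algebra $\mathcal A$, and $\K_*(\mathcal A)$ for its topological K-theory.

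\subsection{Operator algebras and crossed products}

An \emph{operator algebra} is a closed subalgebra $E\subseteq\B(K)$, together with its matrix norms. It is a \emph{$G$-operator algebra} if $G$ acts on it by completely isometric automorphisms. The \emph{regular representation} on $\ell^2(G)\otimes K$ is given by
$$(a\xi)(x)=(x^{-1}\cdot a)\xi(x),\qquad (\lambda_g\xi)(x)=\xi(g^{-1}x).$$
The closure of the algebraic crossed product $E[G]$ in this representation is denoted by $E\rtimes G$; see \cite{KR}. All crossed products in this paper are reduced.

The algebra $E$ embeds equivariantly into the C*-algebra $\ell^\infty(G,\B(K))$, and $E\rtimes G$ is the closure of $E[G]$ in the crossed product of that C*-algebra. The following facts are standard for C*-algebras. The maps involved respect algebraic crossed products, so the facts hold for operator algebras by restriction.
\begin{itemize}
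\item[(F1)] Equivariant completely bounded maps extend to tensor products and crossed products. Hence an extension of $G$-C*-algebras with an equivariant completely bounded linear section remains exact after applying $(\,\cdot\otimes E)\rtimes G$.
\item[(F2)] If $V$ is a unitary representation of $G$, then $(\Kc(V)\otimes E)\rtimes G\cong\Kc(V)\otimes(E\rtimes G)$.
\item[(F3)] Suppose that $E=\bigoplus_{z\in Z}E_z$ is a $c_0$-direct sum whose summands are permuted according to an action of $G$ on $Z$. Then Green's imprimitivity theorem gives
$$\K_*(E\rtimes G)\cong\bigoplus_{[z]\in G\backslash Z}\K_*(E_z\rtimes G_z).$$
\item[(F4)] Crossed products by direct and semidirect products can be formed in stages. If $F$ is finite, then $E\rtimes F\cong(E\otimes\B(\ell^2(F)))^F$.
\end{itemize}

Operator algebras need not be closed under inverses. The following observation will be enough for us.

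\begin{lemma}\label{lem: paths}
Let $\mathcal A\subseteq\B(K)$ be a closed subalgebra, and let $(z_t)_{t\in[0,1]}$ be a continuous path in $\mathcal A$ such that every $1+z_t$ is invertible in $\B(K)$. If $(1+z_t)^{-1}-1$ belongs to $\mathcal A$ for one value of $t$, then it does for all $t$.
\end{lemma}
\begin{proof}
The set of such $t$ is closed by continuity of inversion, and it is open by the Neumann series.
\end{proof}

\subsection{The assembly map}

By a \emph{homology theory for $G$} we mean a functor $h$ from $G$-C*-algebras to $\Z/2$-graded abelian groups with the following properties:
\begin{itemize}
\item it is homotopy invariant and countably additive;
\item it inverts the inclusions $A\otimes\Kc(V)\to A\otimes\Kc(V\oplus V')$, for unitary representations $V\neq0$ and $V'$;
\item it has natural six-term exact sequences for extensions with an equivariant completely positive section.
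\end{itemize}
By (F1) and (F2), every $G$-operator algebra $E$ defines a homology theory
$$h^E(A)=\K_*((A\otimes E)\rtimes G).$$

The first part of the next theorem follows from \cite{Thomsen} and \cite{Meyer00}. The other two parts are proved in \cite[Sections 4 and 5]{MN}.

\begin{theorem}\label{thm: MN}
Let $G$ be a group.
\begin{itemize}
\item[(i)] Every homology theory for $G$ factors uniquely through $\KK^G$.
\item[(ii)] There is an exact triangle $P_G\to\C\to W_G\to P_G[1]$ in $\KK^G$ with the following properties. The algebra $P_G$ belongs to the localizing subcategory generated by the algebras $\Ind_L^GY$, with $L\le G$ finite. The algebra $W_G$ is zero in $\KK^L$ for every finite $L\le G$.
\item[(iii)] For a $G$-C*-algebra $A$, the Baum--Connes assembly map with coefficients in $A$ is isomorphic to $h^A(P_G)\to h^A(\C)$.
\end{itemize}
\end{theorem}

Exact triangles are isomorphic to mapping cone triangles, so homology theories send them to long exact sequences. In particular, if $h$ vanishes on all algebras induced from finite subgroups, then
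\begin{equation}\label{eq: localizing}
h(P_G)=0\quad\mbox{ and }\quad h(\C)\cong h(W_G).
\end{equation}

\begin{definition}
We say that $G$ satisfies the \emph{Baum--Connes conjecture with operator algebra coefficients}, abbreviated $\BCop$, if $h^E(P_G)\to h^E(\C)$ is an isomorphism for every $G$-operator algebra $E$. Equivalently,
$$\K_*((W_G\otimes E)\rtimes G)=0\quad\mbox{ for all }E.$$
\end{definition}

By Theorem \ref{thm: MN} (iii), $\BCop$ implies the usual conjecture with coefficients. Groups with the Haagerup property satisfy $\BCop$, because $W_G$ is zero in $\KK^G$ for them (\cite{HK}, \cite[Section 8]{MN}).

\begin{definition}
A $G$-operator algebra $E$ is \emph{locally acyclic} if $\K_*((Y\otimes E)\rtimes L)=0$ for every finite subgroup $L\le G$ and every $L$-C*-algebra $Y$.
\end{definition}

This property is preserved by restricting to a subgroup and by tensoring with a $G$-C*-algebra.

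\begin{lemma}\label{lem: criterion}
A group $G$ satisfies $\BCop$ if and only if $\K_*(E\rtimes G)=0$ for every locally acyclic $G$-operator algebra $E$.
\end{lemma}
\begin{proof}
If $E$ is locally acyclic, then $h^E$ vanishes on algebras induced from finite subgroups by (F3). Hence $h^E(P_G)=0$, which gives the ``only if'' implication. For the converse, Theorem \ref{thm: MN} (i), applied to the finite subgroups of $G$, shows that $W_G\otimes E$ is locally acyclic for every $E$.
\end{proof}

\subsection{Formal permanence properties}

The C*-algebraic versions of the following statements are in \cite{Oyono} and \cite{CE}.

\begin{proposition}\label{prop: formal}
The following hold.
\begin{itemize}
\item[(i)] $\BCop$ passes to subgroups.
\item[(ii)] Let $q\colon G\to Q$ be a surjective homomorphism. If $Q$ satisfies $\BCop$, and so does $q^{-1}(L)$ for every finite $L\le Q$, then $G$ satisfies $\BCop$.
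\item[(iii)] $\BCop$ passes to finite direct products.
\end{itemize}
\end{proposition}
\begin{proof}
We use Lemma \ref{lem: criterion} throughout.

(i) Let $H\le G$ and let $E$ be a locally acyclic $H$-operator algebra. The induced algebra $\Ind_H^GE$ is a direct sum indexed by $G/H$. Applying (F3) to the finite subgroups of $G$ shows that it is locally acyclic. By (F3) again,
$$\K_*(E\rtimes H)\cong\K_*(\Ind_H^GE\rtimes G)=0.$$

(ii) Let $E$ be a locally acyclic $G$-operator algebra. Set $E'=(c_0(Q)\otimes E)\rtimes G$, and let $Q$ act on it by right translation on $c_0(Q)$. For $L\le Q$, the group $G\times L$ acts transitively on $Q$ with stabilizer isomorphic to $q^{-1}(L)$. For every $L$-C*-algebra $Y$, facts (F3) and (F4) therefore give
$$\K_*((Y\otimes E')\rtimes L)\cong\K_*((Y\otimes E)\rtimes q^{-1}(L)).$$
Taking $L$ finite shows that $E'$ is locally acyclic. Taking $L=Q$ and $Y=\C$ then shows that $\K_*(E\rtimes G)=0$.

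(iii) By (ii), it suffices to treat $N\times F$, where $N$ satisfies $\BCop$ and $F$ is finite. If $E$ is locally acyclic for $N\times F$, then $E\rtimes F$ is locally acyclic for $N$ by (F4). Hence $\K_*(E\rtimes(N\times F))=0$.
\end{proof}

\section{Linear operations and tensor powers}

In this section we show that a K-theoretic vanishing statement for a group $N$, valid for all operator algebra coefficients, implies the corresponding statement for tensor powers and wreath products.

\subsection{Scaling and linearization}

The first lemma turns a uniform invertibility condition into a norm estimate, after a similarity in one tensor factor.

\begin{lemma}\label{lem: scaling}
Let $X\in\B(H\otimes K)$. Set $L=K\otimes\ell^2$ and $\widetilde X=X\otimes1\in\B(H\otimes L)$. Suppose that there is $C>0$ such that
$$\|\xi\|\le C\|\xi-(1\otimes\Delta)\widetilde X\xi\|$$
for all $\xi\in H\otimes L$ and all contractions $\Delta\in\B(L)$. Then there is an invertible $s\in\B(H)$ such that $\|(s\otimes1)X(s^{-1}\otimes1)\|\le1$.
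\end{lemma}
\begin{proof}
Fix $c>\max\{1,C^2\|X\|^2\}$, and set $\mathcal M=\{M\in\B(H)\colon1\le M\le c\}$. It suffices to find $M\in\mathcal M$ with $X^*(M\otimes1)X\le M\otimes1$, since we can then take $s=M^{1/2}$.

Suppose that there is no such $M$. Then the weak* compact convex set
$$\{M\otimes1-X^*(M\otimes1)X\colon M\in\mathcal M\}$$
is disjoint from the positive cone. By the Hahn--Banach theorem, some normal state is strictly negative on this set. That state is given by a unit vector $\xi\in H\otimes L$.

Identify $H\otimes L$ with the Hilbert--Schmidt operators from $\overline L$ to $H$. Let $a$ and $b$ correspond to $\xi$ and $\widetilde X\xi$. Then
$$\tr(M(aa^*-bb^*))<0\quad\mbox{ for all }M\in\mathcal M.$$
Let $\delta$ and $\delta'$ be the positive and negative parts of $aa^*-bb^*$, and let $e$ be the support projection of $\delta$. Taking $M=1+(c-1)e$ gives
$$c\,\tr(\delta)<\tr(\delta')\le\tr(bb^*)\le\|X\|^2.$$
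Since $aa^*\le bb^*+\delta$, Douglas' factorization lemma provides contractions $u$ and $v$ with $a=bu+\delta^{1/2}v$. The operator $bu$ corresponds to $(1\otimes\Delta)\widetilde X\xi$, where the contraction $\Delta$ is the transpose of $u$. Therefore
$$1\le C\|a-bu\|_2\le C\,\tr(\delta)^{1/2}\le C\|X\|c^{-1/2}<1,$$
which is a contradiction.
\end{proof}

The next lemma is Higman's trick, carried out along a path.

\begin{lemma}\label{lem: Higman}
Let $\mathcal A$ be an operator algebra, and let $\mathcal L\subseteq\mathcal A$ be a linear subspace that generates a dense subalgebra. Let $z\in\mathcal L$ be such that $1+z$ is invertible in $\mathcal A^+$ and has trivial class in $\K_1(\mathcal A)$. Then there exist $m\ge1$ and a piecewise linear path $(z_t)$ in $\M_m(\mathcal L)$, from $z\oplus0$ to $0$, such that every $1+z_t$ is invertible in $\M_m(\mathcal A^+)$.
\end{lemma}
\begin{proof}
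For some $k$, there is a path $(a_t)$ in $\M_k(\mathcal A)$ from $z\oplus0$ to $0$ with every $1+a_t$ invertible. After a small perturbation, we may assume that the path is piecewise linear and that its vertices lie in the algebra generated by $\M_k(\mathcal L)$. Thus
$$a_t=l_t+\sum_i\varphi_i(t)\,x_{i,1}\cdots x_{i,n_i}.$$
Here $(l_t)$ is a piecewise linear path in $\M_k(\mathcal L)$, the $x_{i,j}$ belong to $\M_k(\mathcal L)$, we have $n_i\ge2$, and the $\varphi_i$ are piecewise linear functions vanishing at $0$ and $1$.

For a monomial $\varphi(t)x_1\cdots x_n$ in this sum, consider the row, the square matrix and the column
$$\big(\varphi(t)x_1,0,\dots,0\big),\qquad
\begin{pmatrix}0&-x_2&&\\&\ddots&\ddots&\\&&0&-x_{n-1}\\&&&0\end{pmatrix},\qquad
\begin{pmatrix}0\\\vdots\\0\\-x_n\end{pmatrix},$$
each of block size $n-1$. Let $b_t$ be the concatenation of these rows, $\nu$ the direct sum of the square matrices, and $c$ the concatenation of the columns. Set
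$$z_t=\begin{pmatrix}l_t&b_t\\c&\nu\end{pmatrix}.$$
The matrix $\nu$ is nilpotent, and the Schur complement
$$1+l_t-b_t(1+\nu)^{-1}c$$
equals $1+a_t$. Hence $1+z_t$ is invertible. Since $b_0=b_1=0$, we may scale $c$ and $\nu$ linearly to zero at both ends without losing invertibility. This gives the required path.
\end{proof}

\subsection{Linear operations}

Fix a group $N$ and an $N$-C*-algebra $W\subseteq\B(H_W)$. Represent $W\rtimes N$ regularly on $H_0=\ell^2(N)\otimes H_W$. Fix linearly independent elements $w_1,\dots,w_r\in W$ and a finite set $S\subseteq N$. Set
$$J=\{1,\dots,r\}\times S,\qquad e_{(i,g)}=w_i\lambda_g.$$

A \emph{coefficient system} on a Hilbert space $K$ is a family $f=(f_j)_{j\in J}$ in $\ell^\infty(N,\B(K))$. Elements of $\ell^\infty(N,\B(K))$ act diagonally on $H_0\otimes K$, and $N$ acts on them by left translation.

\begin{definition}
A \emph{linear operation of size $m$} is an element
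$$\theta=\sum_l(h_l,j_l)\otimes c_l\in\C[N\times J]\odot\M_m(W[N]).$$
Its value on a coefficient system $f$ is
$$\theta(f)=\sum_l(h_l\cdot f_{j_l})\,c_l\in\B(H_0^m\otimes K).$$
The \emph{tautological operation} $\zeta=\sum_j(1,j)\otimes e_j$ has size one, and $\zeta(f)=\sum_jf_je_j$.
\end{definition}

Linear operations respect direct sums and amplifications of coefficient systems. They also satisfy
\begin{equation}\label{eq: bimodule}
\theta(afb)=(1\otimes a)\,\theta(f)\,(1\otimes b)\quad\mbox{ for all }a,b\in\B(K).
\end{equation}

\begin{definition}
Let $R\ge1$. An operator $z$ is \emph{$R$-regular} if $1+z$ is invertible and
$$\|z\|\le R,\qquad\|z(1+z)^{-1}\|\le R.$$
A linear operation $\theta$ is \emph{$R$-valid} if there is $C>0$ with the following property: whenever $\zeta(f)$ is $R$-regular, the operator $1+\theta(f)$ is invertible and $\|(1+\theta(f))^{-1}\|\le C$.
\end{definition}

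We have no control over the constant $C$. The next proposition shows that, up to similarity, it can be replaced by a bound that does not depend on $\theta$.

\begin{proposition}\label{prop: improvement}
Let $\theta$ be a $3R$-valid operation of size $m$, and let $f$ be a coefficient system on $K$ such that $\zeta(f)$ is $R$-regular. Then there is an invertible $s\in\B(H_0^m)$ such that $(s\otimes1)\theta(f)(s^{-1}\otimes1)$ is $2R$-regular.
\end{proposition}
\begin{proof}
Set $x=\theta(f)$ and $\varepsilon=1/(2R)$. The operator $1+x$ is invertible. It suffices to verify the hypothesis of Lemma \ref{lem: scaling} for
$$X=\varepsilon\big(x\oplus x(1+x)^{-1}\big)\in\B(H_0^m\otimes(K\oplus K)).$$

Let $L=(K\oplus K)\otimes\ell^2$, and let $q\in\B(L)$ be the projection onto the second summand. Let $\widetilde f$ be the amplification of $f$ to $L$, and set $\widetilde z=\zeta(\widetilde f)$ and $\widetilde x=\theta(\widetilde f)$. We write $a$ for $1\otimes a$ when $a\in\B(L)$. Then
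$$\widetilde X=\varepsilon\,\widetilde x(1+q\widetilde x)^{-1},$$
and $y=\widetilde z(1+q\widetilde z)^{-1}$ satisfies $\|y\|\le R$.

Let $\Delta\in\B(L)$ be a contraction, and set $f'=(q-\varepsilon\Delta)\widetilde f$. By \eqref{eq: bimodule}, we have $\|\zeta(f')\|\le\frac32R$ and
$$1+\zeta(f')=(1-\varepsilon\Delta y)(1+q\widetilde z).$$
Since $\|\varepsilon\Delta y\|\le\frac12$, this operator is invertible, and
$$\|\zeta(f')(1+\zeta(f'))^{-1}\|=\|(q-\varepsilon\Delta)y(1-\varepsilon\Delta y)^{-1}\|\le3R.$$
Thus $\zeta(f')$ is $3R$-regular. Using \eqref{eq: bimodule} again, we get
$$1+\theta(f')=(1-\Delta\widetilde X)(1+q\widetilde x).$$
Hence $1-\Delta\widetilde X$ is invertible, and its inverse has norm at most $C(1+\|x\|)$. This bound does not depend on $\Delta$, as required.
\end{proof}

We now use the K-theoretic hypothesis to produce valid operations.

\begin{proposition}\label{prop: existence}
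Suppose that $W=C_0(0,1)\otimes W_0$, with trivial action on the first factor. Suppose also that $\K_1((W\otimes D)\rtimes N)=0$ for every $N$-operator algebra $D$. Then for every $R\ge1$ there exist $m\ge1$ and a piecewise linear path $(\theta_t)_{t\in[0,1]}$ of $R$-valid operations of size $m$ such that $\theta_0=\zeta\oplus0$ and $\theta_1=0$.
\end{proposition}
\begin{proof}
Let $\mathcal F$ be the set of all coefficient systems $f$ on $\ell^2$ for which $\zeta(f)$ is $R$-regular. For $g\in S$, the $(x,g^{-1}x)$-entry of $\zeta(f)$ is
$$\sum_i(x^{-1}\cdot w_i)\otimes f_{(i,g)}(x).$$
Since the $w_i$ are linearly independent, the norms $\|f_j\|$ are bounded uniformly for $f\in\mathcal F$. We may thus define
$$d_j=(f_j)_{f\in\mathcal F}\in\mathcal D=\prod_{f\in\mathcal F}\ell^\infty(N,\B(\ell^2)).$$
Let $D$ be the closed subalgebra of $\mathcal D$ generated by the translates $h\cdot d_j$, \emph{without taking adjoints}. Set $\mathcal A=(W\otimes D)\rtimes N$. Every operation $\theta$ of size $m$ defines an element $\theta(d)\in\M_m(\mathcal A)$.

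Consider the representation of $W\otimes\mathcal D$ obtained by evaluating each coordinate of $\mathcal D$ at $1\in N$. Its translates are jointly faithful, so the associated regular representation of $(W\otimes\mathcal D)\rtimes N$ is faithful. This representation sends $\theta(d)$ to $\bigoplus_{f\in\mathcal F}\theta(f)$. In particular, $1+\zeta(d)$ is invertible in the unitization of the C*-algebra
$$(W\otimes\mathcal D)\rtimes N=C_0\big((0,1),(W_0\otimes\mathcal D)\rtimes N\big).$$
In this picture, $\zeta(d)$ is a path in $(W_0\otimes D)\rtimes N$ that starts at $0$. By Lemma \ref{lem: paths}, the element $1+\zeta(d)$ is invertible in $\mathcal A^+$.

Let $\mathcal L\subseteq\mathcal A$ be the linear span of the elements $(w\otimes h\cdot d_j)\lambda_g$. Then $\M_m(\mathcal L)$ is exactly the set of elements $\theta(d)$ with $\theta$ of size $m$. The space $\mathcal L$ generates a dense subalgebra of $\mathcal A$, since $W$ is spanned by positive elements and these have roots of all orders.

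As $\K_1(\mathcal A)=0$, Lemma \ref{lem: Higman} applies to $\zeta(d)$. Lift the vertices of the resulting path to linear operations, choosing $\zeta\oplus0$ and $0$ at the ends, and interpolate linearly. For every $f\in\mathcal F$, the operator $1+\theta_t(f)$ is invertible, and
$$\|(1+\theta_t(f))^{-1}\|\le\|(1+\theta_t(d))^{-1}\|.$$
Every coefficient system has an amplification that is unitarily equivalent to one on $\ell^2$. Hence $\theta_t$ is $R$-valid.
\end{proof}

\subsection{The vanishing theorem}

\begin{theorem}\label{thm: powers}
Let $N$ be a group, and let $W$ be an $N$-C*-algebra satisfying the hypotheses of Proposition \ref{prop: existence}. Let $F$ be a group of permutations of $\{1,\dots,n\}$, and set $\Gamma=N^n\rtimes F$. Then
$$\K_*((W^{\otimes n}\otimes E)\rtimes\Gamma)=0$$
for every $\Gamma$-operator algebra $E$.
\end{theorem}
\begin{proof}
Set $E'=E\otimes\B(\ell^2(F))$, with $N^n$ acting trivially on the second factor, and set $B=(W^{\otimes n}\otimes E')\rtimes N^n$. By (F4), the algebra in the statement is isomorphic to $B^F$. We may replace $E$ by its suspension and by its matrix algebras. It is therefore enough to show that $[1+z]=0$ in $\K_1(B^F)$ whenever $z\in B^F$ and $1+z$ is invertible in $(B^F)^+$.

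By approximating $z$ and averaging over $F$, we may assume that it lies in the algebraic crossed product of the algebraic tensor product. For a suitable choice of $w_1,\dots,w_r$ and $S$, we can then write
$$z=\sum_{\mathbf j\in J^n}a_{\mathbf j}\;e_{j_1}\otimes\cdots\otimes e_{j_n},\qquad a_{\mathbf j}\in E'.$$
The coefficients are unique, so the invariance of $z$ means that
\begin{equation}\label{eq: symmetric}
\sigma\cdot a_{\mathbf j}=a_{\sigma\mathbf j}\quad\mbox{ for all }\sigma\in F.
\end{equation}

Given operations $\theta^k=\sum_l(h^k_l,j^k_l)\otimes c^k_l$ of sizes $m_k$, for $k=1,\dots,n$, define
$$(\theta^1\otimes\cdots\otimes\theta^n)(a)=\sum_{l_1,\dots,l_n}\Big((h^1_{l_1},\dots,h^n_{l_n})\cdot a_{(j^1_{l_1},\dots,j^n_{l_n})}\Big)\;c^1_{l_1}\otimes\cdots\otimes c^n_{l_n}.$$
This is an element of $B\otimes\M_{m_1}\otimes\cdots\otimes\M_{m_n}$. If $E'\subseteq\B(K)$, it acts in the regular representation on
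$$H_0^{m_1}\otimes\cdots\otimes H_0^{m_n}\otimes K,$$
where $b\in E'$ acts as the function $x\mapsto x^{-1}\cdot b$ on $N^n$. For a fixed $k$, carry out the summation over all indices except $l_k$. This gives the following description.
\begin{itemize}
\item[$(*)$] The operator $(\theta^1\otimes\cdots\otimes\theta^n)(a)$ equals $\theta^k(f)$, where $f$ is a coefficient system on $\big(\bigotimes_{i\ne k}H_0^{m_i}\big)\otimes K$ that does not depend on $\theta^k$.
\end{itemize}

Choose $R\ge1$ such that $z=\zeta^{\otimes n}(a)$ is $R$-regular. Use Proposition \ref{prop: existence} to choose a path $(\theta_t)$ of $3\cdot2^{n-1}R$-valid operations of size $m$ from $\zeta\oplus0$ to $0$. Fix $t$, and for $0\le k\le n$ set
$$y_k=\big(\theta_t^{\otimes k}\otimes\zeta^{\otimes(n-k)}\big)(a).$$
We claim that there are invertible operators $s_1,\dots,s_n\in\B(H_0^m)$ such that, for each $k$, the conjugate of $y_k$ by $s_1\otimes\cdots\otimes s_k\otimes1$ is $2^kR$-regular.

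The case $k=0$ is the choice of $R$. Suppose that $k<n$ and that $s_1,\dots,s_k$ have been found. By $(*)$, applied to the $(k+1)$-st factor, there is a coefficient system $f$ with
$$y_k=\zeta(f)\quad\mbox{ and }\quad y_{k+1}=\theta_t(f).$$
The operator $s=s_1\otimes\cdots\otimes s_k\otimes1$ acts on the Hilbert space of $f$. By \eqref{eq: bimodule}, the conjugates of $y_k$ and $y_{k+1}$ by $s$ are $\zeta(sfs^{-1})$ and $\theta_t(sfs^{-1})$. The first of these is $2^kR$-regular, so Proposition \ref{prop: improvement} provides $s_{k+1}$. This proves the claim.

It follows that $1+\theta_t^{\otimes n}(a)$ is an invertible operator for every $t$. Let $V=(\C^m)^{\otimes n}$, with $F$ permuting the factors. By \eqref{eq: symmetric}, the map $t\mapsto\theta_t^{\otimes n}(a)$ is a continuous path in $(B\otimes\B(V))^F$. It ends at $0$. It starts at $z\otimes e$, where $e$ is the projection onto the $F$-invariant vector $(1,0,\dots,0)^{\otimes n}$. By Lemma \ref{lem: paths}, we get
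$$[1+z\otimes e]=0\quad\mbox{ in }\K_1\big((B\otimes\B(V))^F\big).$$

Finally, $\ell^2(F)\otimes(1-e)V$ is a multiple of the regular representation of $F$. Hence there is an isomorphism $(B\otimes\B(V))^F\cong\M_{m^n}(B^F)$ that carries $z\otimes e$ to $z\oplus0$. We conclude that $[1+z]=0$ in $\K_1(B^F)$.
\end{proof}

\begin{remark}\label{rem: where}
Non-selfadjoint coefficients are needed only for the algebra $D$ in Proposition \ref{prop: existence}. If $D$ were replaced by the C*-algebra that it generates, the operations $\theta_t$ would also involve the adjoints $f_j^*$. They would then fail to satisfy \eqref{eq: bimodule}, and would not commute with the similarities $s_k$.
\end{remark}

\section{Wreath products and extensions}

In this section we prove the permanence theorems, beginning with wreath products by groups of prime order.

\begin{theorem}\label{thm: wreath}
Let $N$ be a group satisfying $\BCop$, and let $p$ be a prime. Then $\Gamma=N^p\rtimes\Z/p$ satisfies $\BCop$.
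\end{theorem}
\begin{proof}
Let $E$ be a locally acyclic $\Gamma$-operator algebra. For an $N$-C*-algebra $X$, set
$$h(X)=h^E(X^{\otimes p})=\K_*((X^{\otimes p}\otimes E)\rtimes\Gamma).$$
By Lemma \ref{lem: criterion}, we have to show that $h(\C)=0$.

The group $N^p$ satisfies $\BCop$ by Proposition \ref{prop: formal} (iii). Together with (F3), this gives the following.
\begin{itemize}
\item[$(**)$] The functor $h^E$ vanishes on every direct sum of C*-algebras whose summands are permuted by $\Gamma$ with all stabilizers equal to $N^p$.
\end{itemize}

We claim that $h$ is a homology theory for $N$. Homotopy invariance is clear, and stability follows from $\Kc(V)^{\otimes p}=\Kc(V^{\otimes p})$. The algebra $(\bigoplus_iX_i)^{\otimes p}$ is a direct sum indexed by $p$-tuples. Since $p$ is prime, $\Z/p$ permutes the nonconstant tuples freely. Countable additivity therefore follows from $(**)$.

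Now let $0\to I\to X\xrightarrow{q}Y\to0$ be an extension with an equivariant completely positive section $s$. For $U\subseteq\Z/p$, let $X_U\subseteq X^{\otimes p}$ be the range of the completely bounded idempotent that is $1-sq$ on the factors in $U$ and $sq$ on the others. Then $X^{\otimes p}=\bigoplus_UX_U$ as a topological vector space. The subspace
$$I_k=\bigoplus_{|U|\ge k}X_U$$
is the closed $\Gamma$-invariant ideal spanned by the elementary tensors with at least $k$ factors in $I$. Applying $q$ on the factors outside $U$, for each $U$ with $|U|=k$, gives an extension
$$0\to I_{k+1}\to I_k\to\bigoplus_{|U|=k}I^{\otimes U}\otimes Y^{\otimes U^c}\to0.$$
It has an equivariant completely bounded section, induced by $s$. For $0<k<p$, the functor $h^E$ vanishes on the quotient by $(**)$. By (F1), the inclusion $I^{\otimes p}=I_p\to I_1$ thus induces an isomorphism on $h^E$. The extension for $k=0$ now gives the six-term sequence for $h$, and the claim is proved.

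Let $X=\Ind_L^NY$ with $L$ finite. Then $X^{\otimes p}$ is a direct sum indexed by $(N/L)^p$, and $\Gamma$ acts on this set with finite stabilizers. Hence $h(X)=0$, by (F3) and the local acyclicity of $E$. By \eqref{eq: localizing}, we have $h(\C)\cong h(W_N)$.

Since $N$ satisfies $\BCop$, Theorem \ref{thm: powers} applies to $W=C_0(0,1)\otimes W_N$ and gives $h(W)=0$. The six-term sequence of the cone extension of $W_N$ then gives $h(W_N)=0$. Therefore $h(\C)=0$.
\end{proof}

\begin{theorem}\label{thm: finite index}
Let $G$ be a group with a subgroup of finite index that satisfies $\BCop$. Then $G$ satisfies $\BCop$.
\end{theorem}
\begin{proof}
By Proposition \ref{prop: formal} (i), there is a normal subgroup $N$ of finite index that satisfies $\BCop$. Set $F=G/N$.

If $F$ has prime order $p$, then $G$ embeds into $N^p\rtimes\Z/p$ by the Kaloujnine--Krasner theorem. In this case the result follows from Theorem \ref{thm: wreath} and Proposition \ref{prop: formal} (i). By induction along a composition series, it holds whenever $F$ is solvable.

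In general, we use Solomon's induction theorem (\cite[Theorem 8.10]{Isaacs}). It says that the trivial character of $F$ is an integer combination of permutation characters induced from quasi-elementary subgroups. These subgroups are solvable. Thus there are integers $n_i$ and subgroups $N\le G_i\le G$, with $G_i/N$ solvable, such that
$$1=\sum_in_i[\ell^2(G/G_i)]\quad\mbox{ in }\KK^G(\C,\C).$$
The class $[\ell^2(G/G_i)]$ factors through $C(G/G_i)$: it is the unital inclusion followed by the class of the representation on $\ell^2(G/G_i)$.

Let $E$ be locally acyclic. By (F3) and the solvable case,
$$h^E(C(G/G_i))\cong\K_*(E\rtimes G_i)=0.$$
Theorem \ref{thm: MN} (i) now shows that the identity map of $h^E(\C)=\K_*(E\rtimes G)$ is zero.
\end{proof}

We can now state the main result.

\begin{theorem}\label{thm: extensions}
Let $1\to N\to G\to Q\to1$ be an extension of countable groups. If $N$ and $Q$ satisfy the Baum--Connes conjecture with operator algebra coefficients, then so does $G$.
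\end{theorem}
\begin{proof}
The preimage of every finite subgroup of $Q$ satisfies $\BCop$ by Theorem \ref{thm: finite index}. Apply Proposition \ref{prop: formal} (ii).
\end{proof}

\begin{corollary}\label{cor: classical}
Let $N$ be a group satisfying $\BCop$.
\begin{itemize}
\item[(i)] Every group commensurable with $N$ satisfies $\BCop$, and so does $N\wr F$ for every finite group $F$. In particular, $N$ satisfies the conjecture with finite wreath products of \cite{NP}.
\item[(ii)] If $N$ is normal in $G$, and $G/N$ satisfies the usual Baum--Connes conjecture with coefficients, then so does $G$.
\end{itemize}
\end{corollary}
\begin{proof}
Part (i) follows from Proposition \ref{prop: formal} and Theorem \ref{thm: finite index}. For (ii), the preimages of the finite subgroups of $G/N$ satisfy $\BCop$, and hence the usual conjecture with coefficients. The result follows from \cite[Theorem 3.1]{Oyono}.
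\end{proof}

\section{Hyperbolic groups}

In this section we check that Lafforgue's proof accommodates operator algebra coefficients. The argument follows the descent in \cite{Laf12}, and its consequences for C*-coefficients are already in \cite{NP}. We include it to show that Theorem \ref{thm: extensions} applies to groups with property (T).

Let $G$ be a hyperbolic group with word length $\ell$. For $B=\C$ or $B=C[0,1]$, a \emph{cycle of growth $(s,C)$} over $B$ consists of the following data:
\begin{itemize}
\item a graded Hilbert $B$-module $\mathcal E$;
\item an even representation $\pi$ of $G$ on $\mathcal E$ with $\|\pi(g)\|\le e^{s\ell(g)+C}$;
\item an odd operator $T$ such that $T^2-1$ and all $[\pi(g),T]$ are compact.
\end{itemize}
We use three published results.
\begin{itemize}
\item[(a)] The group $G$ has a $\gamma$-element, and it factors through $P_G$ (\cite{KS}, \cite[Section 8]{MN}). For every $s>0$ there is $C$ such that $\gamma$ and $1$ are homotopic through cycles of growth $(s,C)$ (\cite{Laf12}).
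\item[(b)] There are constants $n$ and $c$ with the following property. For every $r\ge1$, the group $G$ is partitioned by $n$ families of sets of diameter at most $cr$, and distinct sets in one family are more than $2r$ apart (\cite{Roe}). Here we use the metric $\ell(xy^{-1})$.
\item[(c)] For every $\alpha\in\KK^G(\C,\C)$ there are a $G$-C*-algebra $A$ and equivariant *-homomorphisms $\mu,\eta\colon A\to\C$ such that $\mu$ is a $\KK^G$-equivalence and $\mu^*\alpha=[\eta]$ (\cite[Appendix]{Laf02}).
\end{itemize}

\begin{theorem}
Every hyperbolic group satisfies $\BCop$.
\end{theorem}
\begin{proof}
Let $E$ be locally acyclic, and set $\mathcal A=E\rtimes G$. As in the proof of Theorem \ref{thm: powers}, it suffices to show that $[1+z]=0$ in $\K_1(\mathcal A)$ whenever $z\in E[G]$ and $1+z$ is invertible in $\mathcal A^+$. Since $h^E(P_G)=0$, the element $\gamma$ acts as zero on $\K_1(\mathcal A)$. We show that it fixes $[1+z]$.

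For a cycle $(\mathcal E,\pi,T)$ of growth $(s,C)$, define a homomorphism
$$\rho\colon E[G]\to\mathcal L(\mathcal E)\otimes\mathcal A,\qquad\rho(b\lambda_g)=\pi(g)\otimes b\lambda_g.$$
Let $y\in E[G]$ be supported in the ball of radius $r\ge1$. Let $U$ be one of the sets in (b), let $U^+$ be its $r$-neighborhood, and fix $u\in U$. In the regular representation,
$$\rho(y)1_U=\Pi\,(1\otimes y)\,1_U\,\Pi^{-1},\quad\mbox{ where }\Pi=\bigoplus_{x\in U^+}\pi(xu^{-1}).$$
The sets $U^+$ coming from one family are disjoint. Hence
$$\|\rho(y)\|\le n\,e^{2C+2s(c+1)r}\|y\|.$$
Applying this to the powers of $y$ shows that the spectral radius of $\rho(y)$ is at most $e^{2s(c+1)r}\|y\|$.

Choose $z'\in E[G]$ such that $(1+z)(1+z')-1$ and $(1+z')(1+z)-1$ have norm at most $\frac12$. By the previous estimate, there is $s>0$ such that $1+\rho(z)$ is invertible in $(\mathcal L(\mathcal E)\otimes\mathcal A)^+$ for every cycle of growth $(s,C)$, whatever the value of $C$.

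Write $\rho=\rho_+\oplus\rho_-$, and let $T_\pm\colon\mathcal E_\pm\to\mathcal E_\mp$ be the components of $T$. The operator
$$\Omega=\begin{pmatrix}2T_+-T_+T_-T_+&T_+T_--1\\1-T_-T_+&T_-\end{pmatrix}\colon\mathcal E_+\oplus\mathcal E_-\to\mathcal E_-\oplus\mathcal E_+$$
is invertible. It intertwines $\rho_+(z)\oplus0$ with $\rho_-(z)\oplus0$ modulo operators in $\Kc(\mathcal E)\otimes\mathcal A$. Therefore
\begin{equation}\label{eq: pairing}
\big(1+\rho_+(z)\oplus0\big)\,\Omega^{-1}\big(1+\rho_-(z)\oplus0\big)^{-1}\Omega
\end{equation}
defines a class in $\K_1(\Kc(\mathcal E)\otimes\mathcal A)$, and hence a class in $\K_1(B\otimes\mathcal A)$ by Kasparov stabilization. The construction commutes with evaluation at the points of $[0,1]$, so it is homotopy invariant. By (a), the cycles $\gamma$ and $1$ give the same class, and this class is $[1+z]$.

It remains to check that, for a unitary cycle, \eqref{eq: pairing} computes the action given by Theorem \ref{thm: MN} (i). Let $(\mathcal E,\phi,\pi,T)$ be an equivariant Kasparov $(A,B)$-cycle. By Fell absorption, the formula
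$$\rho((a\otimes b)\lambda_g)=\phi(a)\pi(g)\otimes b\lambda_g$$
defines a completely contractive homomorphism on $(A\otimes E)\rtimes G$. Thus \eqref{eq: pairing} assigns to each $\alpha\in\KK^G(A,\C)$ a map
$$\alpha_\sharp\colon\K_1((A\otimes E)\rtimes G)\to\K_1(\mathcal A).$$
This assignment is natural in $A$, and $[\eta]_\sharp=\eta_*$ for an equivariant *-homomorphism $\eta$. With $\mu$ and $\eta$ as in (c) for $\alpha=\gamma$, we get $\gamma_\sharp\circ\mu_*=\eta_*$. Hence $\gamma_\sharp=\eta_*\circ\mu_*^{-1}$, which is the action of $\gamma$. We conclude that $[1+z]=\gamma_\sharp[1+z]=0$.
\end{proof}

\begin{corollary}
Consider the smallest class of countable groups that contains the hyperbolic groups and the groups with the Haagerup property, and is closed under subgroups, extensions and overgroups of finite index. Every group in this class satisfies $\BCop$.
\end{corollary}
\begin{proof}
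Combine the previous theorem with Proposition \ref{prop: formal} (i) and Theorems \ref{thm: finite index} and \ref{thm: extensions}.
\end{proof}

\end{document}
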